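\documentclass[12pt]{amsart}
\usepackage[a4paper,top=35mm,bottom=30mm,left=30mm,right=30mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem*{thmA}{Theorem (I)}
\newtheorem*{thmB}{Theorem (II)}
\newtheorem*{thmC}{Theorem (III)}
\newtheorem*{thmD}{Theorem (IV)}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bD}{\mathbb{D}}

\title[Translating solitons with one end and arbitrary genus]{Embedded translating solitons\\ with one end and arbitrary genus}
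\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $g\geq0$ we construct a complete embedded translating soliton in $\R^3$ with genus $g$ and exactly one end. These surfaces are collapsed and have entropy five.

We also construct non-flat complete embedded translators with planar ends. One of them is an annulus of entropy three, which shows that two recent rigidity theorems of Gama--Mart\'in--M\o{}ller are sharp. Finally, we find properly embedded translators whose horizontal projection has a half-plane as its closed convex hull. This is the case of the Chini--M\o{}ller classification that was left without an example.

All of these results follow from one gluing theorem, which assigns a translator to a finite or infinite nearest-neighbor walk on the integers. Its main ingredient is a nondegeneracy property of the pitchfork.
\end{abstract}

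\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A surface $M\subset\R^3$ without boundary is called a translating soliton, or \emph{translator}, when its mean curvature vector obeys
\begin{equation}\label{TSE}
\vec H=\ee_3^\perp,
\end{equation}
so that $M+t\ee_3$ is a mean curvature flow. Translators serve as models of Type II singularities, and they are the minimal surfaces of Ilmanen's metric $e^{x_3}g_{\mathrm{Euc}}$. As in the classical theory of minimal surfaces, a basic question is which topological types and which asymptotic behaviors occur among the complete embedded examples.

Complete translating graphs were classified in \cite{HIMW}, following \cite{Wang,SX}. Beyond graphs, the best understood class is that of complete embedded translators of finite genus and finite entropy which are \emph{collapsed}, i.e.\ contained in a slab. Gama, Mart\'in and M\o{}ller \cite{GMM1,GMM2} showed that outside a vertical cylinder such a surface splits into \emph{wings}, each of planar type or of grim reaper type. If $\omega_P^\pm$ and $\omega_G^\pm$ count the wings of the two types on the right and on the left, then the entropy is \cite[Theorem 8.2]{GMM1}
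\begin{equation}\label{eq:wings}
\lambda(M)=\omega_P^++2\omega_G^+=\omega_P^-+2\omega_G^-.
\end{equation}
In \cite{GMM3} they proved that a connected translator in this class with only planar wings is a plane, as conjectured in \cite{HMWD} (see also \cite{Khan,LT}). They deduced that the only ones with $\lambda<3$ are planes, possibly tilted grim reaper cylinders, and $\Delta$-wings, extending a theorem of Chini \cite{Chini}.

Examples have been scarce. The collapsed translators of finite topology in the literature are discs and annuli \cite{HIMW,HMWS,HMWA}, and none of the non-flat ones has a planar end. Finite positive genus was achieved by D\'avila--del Pino--Nguyen \cite{DPN} and by Smith \cite{Smith}, whose surfaces have three paraboloidal ends. To our knowledge, no complete embedded translator with one end and finite positive genus was known, collapsed or not. For minimal surfaces, the corresponding problem is the existence of helicoids with handles, solved in \cite{WHW,HTW}. Our first main result solves it for translators.

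\begin{thmA}
For every $g\geq0$ there is a complete, connected, embedded, collapsed translator $M_g\subset\R^3$ with genus $g$ and exactly one end. It has entropy $5$, two wings of grim reaper type and six wings of planar type.
\end{thmA}

The surfaces $M_g$ lie in a common slab, satisfy a common curvature bound, and are asymptotic as $x_3\to+\infty$ to the same five planes. Thus these data, together with the wing numbers and the number of ends, place no bound on the genus.

We call an end \emph{planar} if it is a bounded graph $x_1=u(x_2,x_3)$ over the complement of a compact set. By \cite[Theorem (II)]{GMM3}, such an end converges to a vertical plane. The results of \cite{GMM3} exclude a non-flat translator of finite topology all of whose ends are planar. We show that all ends but one can be.

\begin{thmB}
Let $k\geq3$ and $g\geq0$, or let $k=2$ and $g=0$. There is a complete, connected, embedded, collapsed translator with genus $g$ and $k$ ends, of which $k-1$ are planar. It has entropy $k+1$ and exactly two wings of grim reaper type.
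\end{thmB}

\begin{rem}
By \cite{GMM3}, a non-flat translator in the class above has at least one grim reaper wing on each side, and it is simply connected if $\lambda<3$. Theorem (II) shows that both results are sharp. Two grim reaper wings already allow arbitrarily many handles and planar ends, and nontrivial topology already occurs at $\lambda=3$.
\end{rem}

Chini and M\o{}ller \cite[Theorem 3]{CM} proved that the closed convex hull of the horizontal projection of a properly immersed translator is a line, a strip, a half-plane or the whole plane. They remarked that the half-plane was the only case for which no example was known. This case does occur.

\begin{thmC}
For every $g\geq0$ there is a connected, properly embedded translator with genus $g$ and one end whose projection to the $(x_1,x_2)$-plane has a half-plane as its closed convex hull. The same holds for a translator of genus zero with infinitely many planar ends.
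\end{thmC}

Products with Euclidean spaces give the half-space case in all higher dimensions.

The three theorems have a common source. A \emph{walk} is a sequence of integers $(j_i)_{i\in I}$ with $|j_i-j_{i-1}|=1$, indexed by a finite or infinite interval $I\subseteq\Z$ with at least two elements. It is \emph{admissible} if a value taken at an endpoint of $I$ is never taken at an interior point of $I$. We put $J=\bigcup_{i\in I}\{j_i,j_i+1\}$.

\begin{thmD}
For every admissible walk there are a connected, properly embedded translator $M$ of bounded curvature and increasing sequences $(p_j)_{j\in J}$, $(y_i)_{i\in I}$ such that:
\begin{enumerate}[\upshape(1)]
\item as $s\to+\infty$, $M-s\ee_3$ converges to the union of the planes $\{x_1=p_j\}$;
\item the slice $M\cap\{x_2=y_i\}$ consists of graphs over the $x_3$-axis and of one U-shaped arc, whose ends are asymptotic to $x_1=p_{j_i}$ and $x_1=p_{j_i+1}$;
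\item these slices cut $M$ into discs.
\end{enumerate}
\end{thmD}

One should picture a stack of parallel vertical planes, two adjacent members of which are joined at the bottom by a grim reaper fold. As $x_2$ increases, the fold hops from gap to gap according to the walk. Each hop is modeled on the pitchfork of Hoffman--Mart\'in--White \cite{HMWS}. Between two hops the fold forms a long arch, which we take from a trident of large period \cite{Nguyen,HMWT}. The tridents themselves follow the pattern $\dots,0,1,0,1,\dots$, and the translating helicoids of \cite{HMWS} follow $\dots,0,1,2,3,\dots$. The surface $M_g$ corresponds to
\[
0,\,1,\,\underbrace{2,1,\ \dots,\ 2,1}_{g\text{ pairs}},\,2,\,3 .
\]

The general scheme is that of end-to-end gluing, in which a cokernel is compensated by geometric parameters, as in \cite{MP,Ratzkin}. Minimal surfaces indexed by infinite symbol sequences appear in \cite{CT}. Two difficulties are specific to our problem. The first is that the Jacobi operator has no spectral gap along the folds. We prove that the slowly growing Jacobi fields of the pitchfork are detected by two fluxes (Proposition \ref{prop:nondeg}). At each hop, both fluxes can be adjusted by translating everything to the right of that hop, and this gives estimates independent of the walk. The second difficulty is that the sheets going down interact at order one, so that no smallness is available near $x_3=-\infty$. There we truncate the nonlinearity, and afterwards show by the maximum principle that the truncation is inactive.

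Sections \ref{sec:trident} and \ref{sec:jacobi} contain the estimates for the building blocks and their Jacobi fields. In Section \ref{sec:walk} we associate an approximate solution with a walk. The linear and nonlinear problems are solved in Sections \ref{sec:linear} and \ref{sec:nonlinear}. In Section \ref{sec:topology} we compute the topology and prove Theorems (I)--(IV).

\section{Decay estimates for tridents and pitchforks}\label{sec:trident}

We write $\nu=(\nu_1,\nu_2,\nu_3)$ for a unit normal, $A$ for the second fundamental form, $Z$ for the $x_3$-axis, and
\[
\cG=\{x_3=-\log\sin x_1,\ 0<x_1<\pi\}
\]
for the grim reaper cylinder. A \emph{horizontal graph} is a surface $x_1=u(x_2,x_3)$. It satisfies \eqref{TSE} if and only if $Q_{Du}u=0$, where for $\xi\in\R^2$
\begin{equation}\label{eq:Q}
Q_\xi f=\frac1{\sqrt{1+|\xi|^2}}\left(\Delta f-\frac{D^2f(\xi,\xi)}{1+|\xi|^2}+\partial_3f\right).
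\end{equation}

We use the following results of Hoffman--Mart\'in--White. Their coordinates $(x,y,z)$ are our $(-x_2,x_1,-x_3)$.

\begin{thm}[{\cite[Theorem 1 and Sections 2, 4, 7]{HMWT}}]\label{thm:HMW}
For each $a>0$ there are a properly embedded translator $T_a$, the trident, and a number $b=b(a)\in(\pi/2,\pi)$ with the following properties.
\begin{enumerate}[\upshape(1)]
\item $T_a\cap\{x_1=0\}=Z+a\Z\ee_2$. The surface is invariant under the half-turns about these lines and under reflection in $\{x_2=a/2\}$, and $\nu(0)=\pm\ee_2$.
\item $T_a\cap\{x_1>0\}$ is a graph $x_3=v_a(x_1,x_2)$ over $(0,b)\times\R$. The boundary values are $+\infty$ on $\{b\}\times\R$ and on $\{0\}\times(0,a)$, and $-\infty$ on $\{0\}\times(-a,0)$. Moreover $\partial_2v_a>0$ for $|x_2|<a/2$.
\item As $a\to\infty$, the curvature of $T_a$ stays uniformly bounded and $b(a)\to\pi$. Along a sequence $\bA$ tending to infinity, $T_a$ converges smoothly to a pitchfork $P$. This is a properly embedded translator with $P\cap\{x_1=0\}=Z$, such that $P\cap\{x_1>0\}$ is the graph of a function $v_\infty$ on $(0,\pi)\times\R$ with the boundary values of {\upshape(2)} for $a=\infty$.
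\end{enumerate}
\end{thm}

We put $T_\infty=P$ and $b(\infty)=\pi$. In this section $a$ ranges over $\bA\cup\{\infty\}$, and constants do not depend on $a$. By elliptic regularity, all derivatives of $A$ are uniformly bounded.

\begin{lem}\label{lem:limits}
Let $a_n\to\infty$, and let $q_n\in T_{a_n}$ satisfy $|x_2(q_n)|\leq a_n/2$ and $|q_n|\to\infty$. A subsequence of the pointed surfaces $(T_{a_n}-q_n,0)$ converges smoothly to the plane $\{x_1=0\}$ or to a translate of $\cG$. In the second case $|x_2(q_n)|\to\infty$.
\end{lem}

\begin{proof}
The curvature bounds give a complete connected limit. Suppose that $x_2(q_n)$ is bounded. Then $|x_3(q_n)|\to\infty$. As $v_{a_n}\to v_\infty$ locally uniformly in $(0,\pi)\times\R$, the limit is contained in three planes parallel to $\{x_1=0\}$, and so it is one of them.

If $|x_2(q_n)|\to\infty$, larger and larger intrinsic balls about $q_n$ avoid the vertical lines. Hence the limit lies in a slab of width $\pi$ and can be oriented so that $\nu_3\geq0$. If $\nu_3\equiv0$, it is a vertical plane. Otherwise $\nu_3>0$ by the maximum principle, and the limit is convex by \cite{SX}, hence a graph. By \cite{HIMW}, the only complete translating graphs in a slab of width $\pi$ are the translates of $\cG$.
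\end{proof}

At a point where $\nu_1=0$, the limit in Lemma \ref{lem:limits} must be $\cG$, based on its lowest line. So we can fix $R$ such that, for large $a$ and $R\leq|y|\leq a/2$, every critical point of $v_a(\cdot,y)$ is a nondegenerate minimum. In view of the boundary values, there is exactly one critical point if $y>0$, and none if $y<0$. We call
\[
U_a=T_a\cap\{x_1>0,\ R\leq x_2\leq a-R\}
\]
and its congruent copies \emph{folds}, and we call
\[
\Pi_a=T_a\cap\{x_1>0,\ R-a\leq x_2\leq-R\}
\]
and its congruent copies \emph{planar pieces}. The surface $\Pi_a$ is a horizontal graph over a full strip. The limit $\cG$ cannot occur along it, so its gradient is uniformly small far from the edges of the strip. We enlarge $R$ so that the gradient is at most $1$ throughout.

Let $\gamma_a(y)$ be the lowest point of $U_a\cap\{x_2=y\}$, and let $f_a(y)$ be its height. As $y\to\infty$ with $y\leq a/2$, the surface $U_a-(0,y,f_a(y))$ converges to $\cG$ around this point. In particular $f_a'(y)\to0$. Also $f_a'\geq0$ on $[R,a/2]$. Thus, for every $\varepsilon>0$ and all large $a$,
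\begin{equation}\label{eq:fold}
-C\leq f_a(y)\leq\varepsilon y+C_\varepsilon,\qquad R\leq y\leq a/2.
\end{equation}

The next lemma uses the exponential barriers of \cite{GMM2,GMM3}. It is immediate from \eqref{eq:Q} that
\begin{equation}\label{eq:barrier}
Q_\xi\big(e^{\kappa x_2-\theta x_3}\big)\leq0\quad\text{for all }\xi,\qquad\text{provided that }\kappa^2+\theta^2\leq\theta.
\end{equation}

\begin{lem}\label{lem:decay}
Let $0<\varepsilon\leq1/4$ and $\sigma>0$. There are constants $C$, $C_\varepsilon$ and $h=h(\sigma)$ such that the following holds for all large $a$.
\begin{enumerate}[\upshape(i)]
\item Over $\{x_3\geq\varepsilon|x_2|+C_\varepsilon\}$, the surface $T_a$ consists of three horizontal graphs. With $c=-b,0,b$ respectively, they satisfy
\[
|u-c|+|Du|+|D^2u|\leq C_\varepsilon e^{-3x_3/4+\varepsilon|x_2|}.
\]
Consequently, on all of $T_a$,
\begin{equation}\label{eq:global}
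e^{x_3/2}\big(|\nu_2|+|\nu_3|+|A|\big)\leq C_\varepsilon e^{-|x_3|/4+\varepsilon|x_2|}.
\end{equation}
\item For $-a/2\leq x_2\leq-R$, the function whose graph is $\Pi_a$ satisfies
\[
e^{x_3/2}\big(|u-b|+|Du|+|D^2u|\big)\leq Ce^{-(|x_2|+|x_3|)/4}.
\]
\item Over $\{x_3\leq-h\}$, the surface $T_a$ is a single horizontal graph, whose derivatives of orders one to three are at most $\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Gamma_a$ be the orbit of $\{0\}\cup\gamma_a([R,a/2])$ under the symmetries of $T_a$. By Lemma \ref{lem:limits}, far from $\Gamma_a$ the surface is locally smoothly close to a plane $\{x_1=\mathrm{const}\}$. By \eqref{eq:fold}, this applies over the regions in (i) and (iii) once $C_\varepsilon$ and $h$ are large. There the projection along $\ee_1$ is a proper local diffeomorphism onto a simply connected set, so the surface is a finite union of graphs. Their number can be read off from the slice $x_2=R$. This proves (iii) and the first assertion of (i).

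It suffices to prove the remaining estimates for finite $a$, since they pass to the limit. By periodicity, $v_a$ is bounded on closed substrips of $(0,b)\times\R$. Hence the three graphs converge uniformly to $-b,0,b$ as $x_3\to+\infty$. The function $e^{-3x_3/4}\cosh(\varepsilon x_2)$ is a positive supersolution of $Q_{Du}$ by \eqref{eq:barrier}, and it is bounded away from zero on the boundary of the wedge. So a fixed multiple of it dominates $|u-c|$. Interior Schauder estimates bound the derivatives on a slightly smaller wedge. Outside that wedge, \eqref{eq:global} follows from the curvature bound.

On $\Pi_a$, the function $b-u$ is bounded and tends uniformly to zero as $x_3\to+\infty$. By (i) and symmetry, it is at most $C\min(1,e^{-3x_3/4})$ on both edges of the strip. For $\theta\in\{1/4,3/4\}$, comparison with \eqref{eq:barrier} gives
\[
0<b-u\leq Ce^{-\theta x_3}\big(e^{x_2/4}+e^{-(x_2+a)/4}\big).
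\]
We take $\theta=3/4$ where $x_3>0$ and $\theta=1/4$ where $x_3\leq0$, and apply the Schauder estimates again.
\end{proof}

\begin{lem}\label{lem:mult}
In Lemma \ref{lem:limits}, the entire surfaces $T_{a_n}-q_n$ subconverge smoothly, with multiplicity one, to a disjoint union of parallel planes and at most one translate of $\cG$.
\end{lem}

\begin{proof}
If $x_2(q_n)$ is bounded, this follows from Lemma \ref{lem:decay}(i) and (iii). Otherwise we may assume that $x_2(q_n)\to+\infty$. Near $q_n$, the surface then consists of $U_{a_n}$ and a planar piece in $\{x_1<0\}$. Each slice of $U_{a_n}$ lies in $\{0<x_1<b\}$ and is monotone on both sides of its lowest point. So the whole slice is Hausdorff close to a vertical translate of the slice of $\cG$, and its two branches do not come together. The planar piece is a single graph. At all heights reached by the fold it is close to $\{x_1=-\pi\}$, by \eqref{eq:fold} and Lemma \ref{lem:decay}(ii).
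\end{proof}

\section{Jacobi fields of slow growth}\label{sec:jacobi}

On any oriented surface put $E=\langle\vec H-\ee_3,\nu\rangle$, so that \eqref{TSE} reads $E=0$. Under a variation with velocity $X$, the derivative of $E$ is
\begin{equation}\label{eq:variation}
L\langle X,\nu\rangle+\langle X,\nabla E\rangle,\qquad L=\Delta+\ee_3\cdot\nabla+|A|^2.
\end{equation}
We work with the conjugate operator
\[
\cL=e^{x_3/2}Le^{-x_3/2}=\Delta+|A|^2-\tfrac14|\nabla x_3|^2-\tfrac12\Delta x_3,
\]
which is formally self-adjoint and is unchanged when the surface is translated. On a translator, the functions $\psi_\alpha=e^{x_3/2}\nu_\alpha$ solve $\cL\psi_\alpha=0$. The index $\alpha$ will always be $2$ or $3$.

\begin{lem}\label{lem:liouville}
Suppose that $\cL\psi=0$ and $|\psi|\leq Ce^{|x|/8}$. On a vertical plane, $\psi=0$. On $\cG$,
\[
\psi=(c_0+c_1x_2)(\cosh s)^{-1/2},
\]
where $c_0,c_1$ are constants and $s$ is the signed distance in $\cG$ to the lowest line.
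\end{lem}

\begin{proof}
Let $f(s,y)$ solve $\Delta f=Vf$ on $\R^2$, with $V\geq1/4$ and $|f|\leq Ce^{(|s|+|y|)/8}$. Comparison with small multiples of the supersolution $\cosh(s/4)\cosh(y/4)$ gives $f=0$. This settles the case of the plane, where $\cL=\Delta-\frac14$.

On $\cG$ we have $x_3=\log\cosh s$ and $|A|=1/\cosh s$. With $B=\partial_s+\frac12\tanh s$, one computes
\[
\cL=\partial_2^2-B^*B,\qquad BB^*=-\partial_s^2+\tfrac14+\tfrac14(\cosh s)^{-2}.
\]
Thus $f=B\psi$ solves an equation of the above type, and it has the required growth by interior estimates. Hence $B\psi=0$, that is, $\psi=c(x_2)(\cosh s)^{-1/2}$. The equation then gives $c''=0$.
\end{proof}

As a first application, we show that the fold $U_a$ is exponentially close to its mirror image $U_a^*$ in the plane $\{x_1=b/2\}$. By the proof of Lemma \ref{lem:mult}, the two surfaces have the same limits when $\min(x_2,a-x_2)\to\infty$. So, after enlarging $R$ and up to a collar of the boundary, $U_a^*$ is the normal graph over $U_a$ of a small function $\varphi_a$. This function tends to zero with all derivatives as $\min(x_2,a-x_2)\to\infty$.

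\begin{lem}\label{lem:mirror}
Let $d(x)$ be the distance from $(x_2,x_3)$ to $\{(0,0),(a,0)\}$. For large $a\in\bA$,
\[
e^{x_3/2}|\varphi_a|\leq Ce^{-d/8}\quad\text{on }U_a.
\]
The same bound holds for $\nabla\varphi_a$ and $\nabla^2\varphi_a$ at distance at least $1$ from $\partial U_a$.
\end{lem}

\begin{proof}
Put $\psi=e^{x_3/2}\varphi_a$. By Lemma \ref{lem:decay}(i) and \eqref{eq:fold}, we have $e^{d/8}|\psi|\leq Ce^{(3x_2-x_3)/8}$. So $e^{d/8}|\psi|$ attains its maximum at a point $q_a$, and by symmetry we may take $x_2(q_a)\leq a/2$. If the maxima tend to infinity along a sequence, the same bound shows that $x_2(q_a)\to\infty$.

Since $U_a$ and $U_a^*$ both satisfy \eqref{TSE}, $\psi$ solves a homogeneous linear elliptic equation. Near $q_a$, its coefficients converge to those of $\cL$. Hence $\psi(q_a+\cdot)/\psi(q_a)$ subconverges to a nonzero solution of $\cL\zeta=0$, with $|\zeta|\leq e^{|x|/8}$, on a plane or on a translate of $\cG$. In the latter case $\zeta$ vanishes on the lowest line, because $\varphi_a=0$ on $U_a\cap\{x_1=b/2\}$. Both cases contradict Lemma \ref{lem:liouville}. Interior estimates give the bounds for the derivatives.
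\end{proof}

We turn to the pitchfork. Fix a smooth nondecreasing function $\chi\colon\R\to[0,1]$ with $\chi(y)=1$ for $y\geq1$ and $\chi(-y)=1-\chi(y)$, and regard it as a function of $x_2$. We say that a solution of $\cL\zeta=0$ on $P$ has \emph{slow growth} if $|\zeta|\leq Ce^{|x|/16}$. By \eqref{eq:global},
\begin{equation}\label{eq:psi}
|\psi_\alpha|+|\nabla\psi_\alpha|\leq Ce^{-|x_3|/4+|x_2|/16}\quad\text{on }P.
\end{equation}
Thus $\psi_2$ and $\psi_3$ have slow growth, and every $\zeta$ of slow growth has two finite fluxes
\begin{equation}\label{eq:flux}
\cW_\alpha(\zeta)=\int_P\zeta\,[\cL,\chi]\psi_\alpha=\int_P\langle\nabla\chi,\ \zeta\nabla\psi_\alpha-\psi_\alpha\nabla\zeta\rangle.
\end{equation}
The vector field $\zeta\nabla\psi_\alpha-\psi_\alpha\nabla\zeta$ is divergence free. So the fluxes do not change if $\chi(x_2)$ is replaced by $\chi(x_2-y)$.

\begin{prop}[Nondegeneracy of the pitchfork]\label{prop:nondeg}
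If $\psi$ has slow growth on $P$ and $\cW_2(\psi)=\cW_3(\psi)=0$, then $\psi=0$.
\end{prop}

\begin{proof}
\emph{Step 1: the fluxes detect the translations.} Put $P_\pm=P\cap\{\pm x_1>0\}$. Since $\partial_2v_\infty\geq0$, the function $\nu_2$ does not change sign on $P_+$, nor, by symmetry, on $P_-$. As $\nu_2(0)\neq0$, the two signs agree, and the strong maximum principle shows that $\psi_2$ vanishes nowhere on $P$. The function $\psi_3$ vanishes on $Z$ and has a strict sign on $P_+$. By Hopf's lemma, $\partial_\eta\psi_3$ vanishes nowhere on $Z$, where $\eta$ is the outward conormal of $P_+$.

Let $X=\psi_2\nabla\psi_3-\psi_3\nabla\psi_2$. Apply the divergence theorem to $(\chi-1)X$ on $P_+$ and to $\chi X$ on $P_-$. These fields decay exponentially, by \eqref{eq:psi} and Lemma \ref{lem:decay}(ii). Adding the results gives
\[
\cW_3(\psi_2)=-\int_Z\psi_2\,\partial_\eta\psi_3\neq0.
\]
By \eqref{eq:flux}, $\cW_2(\psi_3)=-\cW_3(\psi_2)$ and $\cW_\alpha(\psi_\alpha)=0$. Therefore $(\cW_2,\cW_3)$ is injective on the span of $\psi_2$ and $\psi_3$.

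\smallskip
\emph{Step 2: $\psi$ decays along the wings.} Let $z_n=\gamma_\infty(n)$. Choose $\zeta_n=c_1^n\psi+c_2^n\psi_2+c_3^n\psi_3$, with $c^n$ a unit vector, such that
\begin{equation}\label{eq:moments}
\zeta_n(z_n)=0,\qquad\langle\nabla\zeta_n(z_n),\ee_2\rangle=0.
\end{equation}
The function $|\zeta_n|e^{-|x-z_n|/8}$ attains its maximum over $P$ at a point $q_n$. If $\zeta_n\equiv0$, we take $q_n=0$. We claim that $q_n$ is bounded.

If not, $\zeta_n(q_n+\cdot)/\zeta_n(q_n)$ subconverges to a nonzero solution $\zeta$ on one of the limits in Lemma \ref{lem:limits}, and
\begin{equation}\label{eq:busemann}
|\zeta(x)|\leq\limsup_{n\to\infty}\exp\tfrac18\big(|x+q_n-z_n|-|q_n-z_n|\big)\leq e^{|x|/8}.
\end{equation}
By Lemma \ref{lem:liouville}, the limit is a grim reaper cylinder and $\zeta=(c_0+c_1x_2)(\cosh s)^{-1/2}$. If $q_n-z_n$ has a bounded subsequence, \eqref{eq:moments} forces $c_0=c_1=0$. Otherwise, note that $q_n$ stays at bounded distance from the curve $\gamma_\infty$ or from its image under the half-turn about $Z$. Since $f_\infty'\to0$, the direction of $q_n-z_n$ subconverges to $\pm\ee_2$. Then \eqref{eq:busemann} gives $|\zeta|\leq e^{\pm x_2/8}$, and again $c_0=c_1=0$. This proves the claim.

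It follows that $|\zeta_n(x)|\leq C\exp\frac18(|x-z_n|-|z_n|)$. In the limit we obtain a nontrivial combination $\zeta=c_1\psi+c_2\psi_2+c_3\psi_3$ with $|\zeta|\leq Ce^{-x_2/8}$. Compute its fluxes with $\chi(x_2-y)$ and let $y\to+\infty$. By \eqref{eq:psi}, both vanish. By Step 1, $c_2=c_3=0$, and so $|\psi|\leq Ce^{-x_2/8}$. The same argument applies to the other wing. Hence
\[
|\psi|\leq Ce^{-|x_2|/8}\quad\text{on }P.
\]

\smallskip
\emph{Step 3.} We conclude with the Liouville argument of \cite{BCN}. The quotient $w=\psi/\psi_2$ solves $\operatorname{div}(\psi_2^2\nabla w)=0$. Testing with $w$ times the square of a radial cutoff gives
\[
\int_{P\cap B_r}\psi_2^2|\nabla w|^2\leq\frac C{r^2}\int_{P\cap B_{2r}}\psi^2\leq\frac Cr.
\]
Here we used that $P$ lies in a slab and has uniformly bounded area in unit balls. So $\psi$ is a multiple of $\psi_2$, and by Step 1 it is zero.
\end{proof}

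\section{The surface associated with a walk}\label{sec:walk}

Fix an admissible walk and a large $a\in\bA$. Call a value of the walk \emph{wide} if it is taken at an endpoint of $I$. Choose $(p_j)_{j\in J}$ with $p_{j+1}-p_j=\pi$ if $j$ is wide, and $p_{j+1}-p_j=b(a)$ otherwise. By \emph{gap $j$} we mean the slab $\{p_j<x_1<p_{j+1}\}$. The \emph{steps} of the walk are indexed by $I'=\{i:i-1,i\in I\}$.

Step $i$ passes between the gaps $k-1$ and $k$, where $k=k_i=\max(j_{i-1},j_i)$. Put $a^-=\infty$ if $k-1$ is wide, and $a^-=a$ otherwise. Define $a^+$ in the same way from $k$. Take the surface
\[
\Big(\big(T_{a^-}\cap\{x_1\leq0\}\big)\cup\big(T_{a^+}\cap\{x_1\geq0\}\big)\Big)\cap\{|x_2|\leq a/2\},
\]
reflect it in $\{x_2=0\}$ if $j_i<j_{i-1}$, and translate it by $o_i=(p_k,ia,0)$. We call the result the $i$th \emph{block}. It is a disc, made of two graphs joined along a vertical line, and it lies in $\{p_{k-1}<x_1<p_{k+1}\}$.

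Near its left edge the block consists of a fold in gap $j_{i-1}$ and a planar piece. Near its right edge it consists of a fold in gap $j_i$ and a planar piece. In both cases, the planar piece is asymptotic as $x_3\to+\infty$ to the one among the planes $x_1=p_{k-1},p_k,p_{k+1}$ which does not bound the fold.

Let $\vartheta$ be a cutoff function equal to $1$ on $[0,1/4]$ and to $0$ on $[1/3,\infty)$. We modify the blocks in three ways.

\begin{enumerate}[(M1)]
\item If $a^-\neq a^+$, the two halves meet at a small angle along the vertical line. Over a tubular neighborhood of $Z$ in $P$ of fixed small radius, $T_a$ is a normal graph. By Theorem \ref{thm:HMW}(3) and Lemma \ref{lem:decay}(i),(iii), the graph function tends to zero uniformly with all derivatives as $a\to\infty$, and it is $O(e^{-3x_3/4})$ in $C^2$. We join the halves smoothly by multiplying this function with a cutoff of the signed distance to $Z$.
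\item If a planar piece is the graph of $u$ and is asymptotic to $x_1=p_j$, we replace $u$ by $p_j+\vartheta(|x_2-ia|/a)(u-p_j)$.
\item Suppose that $i,i+1\in I'$, and consider the two folds arriving at the plane $\{x_2=(i+\frac12)a\}$. If $j_{i+1}=j_{i-1}$, they are the two halves of one copy of $U_a$, by Theorem \ref{thm:HMW}(1). Otherwise the first is half of a copy of $U_a$, and the second is half of the corresponding copy of $U_a^*$. In that case we replace the first by the normal graph of $\big(1-\vartheta(|x_2-ia|/a)\big)\varphi_a$.
\end{enumerate}

Over the range $|x_2-ia|\leq a/2$ we add the flat strips $x_1=p_j$, for $j\in J$ with $|j-k_i|\geq2$. If $i$ is an endpoint of $I$, we continue the fold in gap $j_i$ to infinity as the wing of $P$, and we continue the flat sheets as half-planes. Near each plane $\{x_2=(i+\frac12)a\}$, both sides now consist of the same fold in gap $j_i$ and of the planes $x_1=p_j$ with $j\in J\setminus\{j_i,j_i+1\}$. We have therefore obtained a smooth surface $\Sigma$ without boundary.

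Set $\delta=1/32$, and let $d(x)$ be the distance from $(x_2,x_3)$ to $\{(ia,0):i\in I'\}$. From now on all constants, and the meaning of ``$a$ large'', are independent of the walk.

\begin{prop}\label{prop:approx}
For large $a$, the surface $\Sigma$ is properly embedded. It has uniform bounds on $A$ and its derivatives, and a tubular neighborhood of uniform radius. Moreover:
\begin{enumerate}[\upshape(a)]
\item Let $\Sigma_n$ be such surfaces, with $a_n\to\infty$, and let $q_n\in\Sigma_n$. Along a subsequence, $\Sigma_n-q_n$ converges smoothly with multiplicity one, and $d(q_n+\cdot)-d(q_n)$ converges to a $1$-Lipschitz function $d_\infty$. The component of the limit through $0$ is one of the following:
\begin{itemize}
\item a vertical plane;
\item a translate of $\cG$, and then $d_\infty\leq x_2$ or $d_\infty\leq-x_2$;
\item a translate of $P$ or of its reflection in $\{x_2=0\}$, and then $q_n$ lies in a block, at bounded distance from its center $o_i$.
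\end{itemize}
\item $\sup_\Sigma\big(e^{x_3/2+\delta d}|E|+|\nabla E|\big)\to0$ as $a\to\infty$.
\item In $\{|x_2-ia|\leq1\}$, the $i$th block satisfies $e^{x_3/2}(|\nu_2|+|\nu_3|+|A|)\leq Ce^{-|x_3|/4}$, and the rest of $\Sigma$ lies in planes $\{x_1=p_j\}$.
\item Given $\sigma>0$, there is $h>0$ such that for large $a$ the set $\Sigma\cap\{x_3\leq-h\}$ is a union of horizontal graphs $u_k^0$, indexed by the $k$ with $k\pm1\in J$. Their derivatives of orders one to three are at most $\sigma/4$, and
\[
p_{k-1}\leq u_k^0\leq p_{k+1},\qquad u_{k+1}^0-u_k^0\geq2.
\]
On $\{x_2=(i+\frac12)a\}$ we have $u_k^0=p_{k+1}$ if $j_i<k$, and $u_k^0=p_{k-1}$ if $j_i\geq k$.
\end{enumerate}
\end{prop}

\begin{proof}
The changes (M1) and (M3) tend to zero with all derivatives. The change (M2) moves a planar piece away from the middle plane of its block, and where it acts the derivatives of the new graph tend to zero. The flat strips are at distance at least $b-o(1)$ from the block and from each other. So the convergence in (a) follows from Theorem \ref{thm:HMW}(3) and Lemma \ref{lem:mult}, and it implies the first assertions of the proposition.

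If the limit component is $\cG$, let $o_i$ be the center nearest to $q_n$ in the $x_2$-direction. By \eqref{eq:fold}, $q_n-o_i$ diverges in a direction tending to $\pm\ee_2$. This gives $d_\infty\leq\pm x_2$.

The error $E$ is supported where the blocks were modified. For (M1), we have $|E|\leq\min(o(1),Ce^{-3x_3/4})$ and $d\leq|x_3|+1$. For (M2) and (M3), Lemmas \ref{lem:decay}(ii) and \ref{lem:mirror} give $e^{x_3/2}|E|\leq Ce^{-d/8}$, on a set where $d\geq a/4-1$. Also $\nabla E\to0$ uniformly, by (a). This proves (b).

Part (c) follows from \eqref{eq:global} and the bound in (M1). Part (d) follows from Lemma \ref{lem:decay}(iii). During step $i$ the sheet with $k=k_i$ moves between $p_{k+1}$ and $p_{k-1}$, while its neighbors rest at $p_{k-2}$ and $p_{k+2}$.
\end{proof}

\section{Uniform solvability of the linear problem}\label{sec:linear}

For $i\in I'$, put $\chi_i=\chi(x_2-ia)$ and define on $\Sigma$
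\[
w_{i\alpha}=[\cL,\chi_i]\psi_\alpha.
\]
By Proposition \ref{prop:approx}(c), $w_{i\alpha}$ is supported in the part of the $i$th block where $|x_2-ia|\leq1$, and
\begin{equation}\label{eq:w}
|w_{i\alpha}|\leq Ce^{-|x-o_i|/4}.
\end{equation}
Let $\bD_q$ be the intrinsic unit disc about $q\in\Sigma$. For functions $\psi,F$ on $\Sigma$ and families $t=(t_{i\alpha})$ of real numbers, we use the norms
\begin{gather*}
\|\psi\|_{2}=\sup_qe^{\delta d(q)}\|\psi\|_{W^{2,4}(\bD_q)},\qquad
\|F\|_{0}=\sup_qe^{\delta d(q)}\|F\|_{L^4(\bD_q)},\\
\|t\|=\sup_{i,\alpha}|t_{i\alpha}|.
\end{gather*}

\begin{prop}\label{prop:linear}
There is a constant $C_0$ such that, for large $a$ and every $F$ with $\|F\|_0<\infty$, the equation
\begin{equation}\label{eq:linear}
\cL\psi+\sum_{i,\alpha}t_{i\alpha}w_{i\alpha}=F
\end{equation}
has a solution with $\|\psi\|_2+\|t\|\leq C_0\|F\|_0$.
\end{prop}

We obtain this by duality from the following a priori estimate.

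\begin{lem}\label{lem:apriori}
For large $a$ and all $\zeta\in C_c^\infty(\Sigma)$,
\[
\int_\Sigma|\zeta|e^{-\delta d}\leq C\bigg(\int_\Sigma|\cL\zeta|e^{-\delta d}+\sum_{i,\alpha}\Big|\int_\Sigma\zeta w_{i\alpha}\Big|\bigg).
\]
\end{lem}

\begin{proof}
Otherwise there are surfaces $\Sigma_n$, with $a_n\to\infty$, and functions $\zeta_n$ for which the left side equals $1$ and the expression in parentheses is at most $1/n$. Let $\mu_n$ be the sum of the measure $(|\zeta_n|+n|\cL\zeta_n|)e^{-\delta d}\,dA$ and of point masses $n\sum_\alpha|\int\zeta_nw_{i\alpha}|$ at the points $o_i$. Its total mass is at most $2$. By Fubini's theorem and the uniform local geometry,
\[
\int_{\Sigma_n}\Big(\int e^{-\delta|x-q|/2}d\mu_n(x)\Big)dA(q)\leq C,\qquad
\int_{\Sigma_n}\Big(\int_{\bD_q}|\zeta_n|e^{-\delta d}\Big)dA(q)\geq C^{-1}.
\]
So there is a point $q_n$ at which the first inner integral is at most a fixed multiple of the second. Multiply $\zeta_n$ by a constant so that $\int_{\bD_{q_n}}|\zeta_n|=1$. Then
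\begin{align}
\int_{\Sigma_n}\big(|\zeta_n|+n|\cL\zeta_n|\big)e^{-\delta(d-d(q_n))-\delta|x-q_n|/2}&\leq C,\label{eq:pick1}\\
n\,e^{-\delta|o_i-q_n|/2}\Big|\int_{\Sigma_n}\zeta_nw_{i\alpha}\Big|&\leq C\quad\text{for all }i,\alpha.\label{eq:pick2}
\end{align}

Let $S$ be the limit component given by Proposition \ref{prop:approx}(a). Local $L^1$ bounds for $\zeta_n$ and $\cL\zeta_n$ give local $W^{1,1}$ bounds. So $\zeta_n(q_n+\cdot)$ subconverges in $L^1_{\mathrm{loc}}$ to a nonzero solution of $\cL\zeta=0$ on $S$. By \eqref{eq:pick1} and interior estimates,
\[
|\zeta|\leq Ce^{\delta d_\infty+\delta|x|/2}\leq Ce^{|x|/16}.
\]

If $S$ is a plane, this contradicts Lemma \ref{lem:liouville}. If $S$ is a grim reaper cylinder, then $d_\infty\leq\pm x_2$, so $\zeta$ tends to zero in one direction along the lowest line. Lemma \ref{lem:liouville} again gives $\zeta=0$.

If $S$ is a pitchfork, then $q_n-o_i$ is bounded for some $i=i(n)$. By \eqref{eq:w} and \eqref{eq:pick1}, the tails of the integrals $\int\zeta_nw_{i\alpha}$ are uniformly small. So these integrals converge, up to sign, to $\cW_\alpha(\zeta)$. By \eqref{eq:pick2} both fluxes vanish, contradicting Proposition \ref{prop:nondeg}.
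\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:linear}]
In dimension two, the $L^{4/3}$ norm of $\zeta$ on $\bD_q$ is controlled by the $L^1$ norms of $\zeta$ and $\cL\zeta$ on the concentric disc of radius $2$. Hence
\[
\Big|\int_\Sigma F\zeta\Big|\leq C\|F\|_0\int_\Sigma\big(|\zeta|+|\cL\zeta|\big)e^{-\delta d}.
\]
By Lemma \ref{lem:apriori}, the assignment $\big(\cL\zeta,(\int\zeta w_{i\alpha})_{i,\alpha}\big)\mapsto\int F\zeta$ is a well-defined linear functional, of norm at most $C\|F\|_0$, on a subspace of $L^1(e^{-\delta d}dA)\times\ell^1$. The Hahn--Banach theorem represents it by a pair $(\psi,t)$ with $e^{\delta d}|\psi|+\|t\|\leq C\|F\|_0$. This pair solves \eqref{eq:linear} in the sense of distributions. Interior $W^{2,4}$ estimates and \eqref{eq:w} give the bound on $\|\psi\|_2$.
\end{proof}

\section{The nonlinear problem}\label{sec:nonlinear}

Let $\sigma>0$ be small, and let $h$ be given by Proposition \ref{prop:approx}(d). Choose a vector field $Y$ along $\Sigma$, with derivatives bounded independently of $\sigma$ and $h$, such that
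\[
\langle Y,\nu\rangle=1,\qquad Y=\nu\ \text{ for }x_3\geq-h,\qquad Y=\ee_1/\nu_1\ \text{ for }x_3\leq-h-1.
\]
For small $\|t\|$, the locally finite sum
\[
S_t(x)=x+\sum_{i,\alpha}\big(\chi_i(x)-\chi_i(0)\big)t_{i\alpha}\ee_\alpha
\]
defines a $2$-bi-Lipschitz diffeomorphism of $\R^3$. It preserves $x_1$, and it is locally a translation outside the slabs $\{|x_2-ia|\leq1\}$. We also write $S_t$ for the induced map of the $(x_2,x_3)$-plane. We look for a translator parametrized by
\begin{equation}\label{eq:Phi}
\Phi(q)=S_t\big(q+\varphi(q)Y(q)\big),\qquad q\in\Sigma.
\end{equation}
On $\{x_3\leq-h-1\}$, the map $\Phi$ parametrizes the horizontal graphs of the functions
\[
\tilde u_k=u_k\circ S_t^{-1},\qquad\text{where }u_k=u_k^0+\varphi/\nu_1.
\]

\begin{thm}\label{thm:main}
If $\sigma$ is small and $a\in\bA$ is then large, for every admissible walk there are a smooth $\varphi$ and a family $t$ such that $\Phi$ is a proper embedding and $M=\Phi(\Sigma)$ is a translator. The curvature of $M$ is bounded independently of the walk. Moreover
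\[
|Du_k|\leq1,\qquad p_{k-1}-1\leq u_k\leq p_{k+1}+1,
\]
and $\|t\|+\sup e^{x_3/2}(|\varphi|+|\nabla\varphi|)$ can be made as small as we wish by increasing $a$.
\end{thm}

The last bound allows $\varphi$ to grow exponentially as $x_3\to-\infty$. To deal with this, fix a smooth $2$-Lipschitz map $\tau\colon\R^2\to B_{2\sigma}(0)$ which is the identity on $B_\sigma(0)$. We need two elementary facts.

\begin{lem}\label{lem:bottom}
There is $\sigma_0>0$ with the following properties.
\begin{enumerate}[\upshape(i)]
\item On a half-plane $\{x_3\leq c\}$, let $f$ solve a homogeneous linear equation without zeroth order term, whose coefficients are within $\sigma_0$ of those of $\Delta+\partial_3$. If $|f|\leq Ce^{-x_3/2}$, then $f$ lies between the infimum and the supremum of its boundary values.
\item If $\sigma<\sigma_0$, there is $r=r(\sigma)$ such that every smooth solution of $Q_{\tau(Df)}f=0$ on $B_r(0)$ with oscillation at most $10$ satisfies $|Df(0)|\leq\sigma$.
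\end{enumerate}
\end{lem}

\begin{proof}
(i) The function $\beta=e^{-3x_3/4}\cosh(x_2/4)$ satisfies $(\Delta+\partial_3)\beta=-\beta/8$, and its derivatives are $O(\beta)$. So it is a supersolution when $\sigma_0$ is small. Both $f$ and the constants are $o(\beta)$ at infinity in the half-plane. Apply the maximum principle to $\pm f-\varepsilon\beta$, and let $\varepsilon\to0$.

(ii) The coefficients are close to constants. So interior $W^{2,4}$ estimates, followed by Schauder estimates, bound all derivatives of $f$. If the claim fails, we obtain a bounded nonconstant entire solution with bounded derivatives. Choose a direction $e$ with $m=\sup\partial_ef>0$. After passing to a limit of translates, we may assume that the supremum is attained. Now $\partial_ef$ solves a linear elliptic equation without zeroth order term, so $\partial_ef\equiv m$. This is impossible for bounded $f$.
\end{proof}

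\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $\varphi=e^{-x_3/2}\psi$ and let
\[
K=\{(\psi,t):\|\psi\|_2+\|t\|\leq\rho\}.
\]
On $K$ we have $|\varphi|+|\nabla\varphi|\leq C\rho e^{-x_3/2}$. The constants are chosen in the following order: first $\sigma$, which determines $h$ and $r$; then $\rho$, so small that $\rho e^{h/2+r}$ is much smaller than $\sigma$; and finally $a$. Below, $C$ is independent of these choices, and $o(1)$ refers to $a\to\infty$. By the choice of $\rho$,
\begin{equation}\label{eq:overlap}
|D\tilde u_k|\circ S_t\leq\sigma\qquad\text{for }-h-2-2r\leq x_3\leq-h-1.
\end{equation}

\smallskip
\emph{Step 1: the truncated equation.} On $\{x_3\geq-h-2\}$, let $\cE(\varphi,t)$ be the quantity $\langle\vec H-\ee_3,\nu\rangle$ of the immersion $\Phi$. On the $k$th sheet over $\{x_3\leq-h-2\}$, put
\[
\cE(\varphi,t)=\operatorname{sign}(\nu_1)\,\big(Q_{\tau(D\tilde u_k)}\tilde u_k\big)\circ S_t.
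\]
By \eqref{eq:overlap}, the two formulas agree near $x_3=-h-2$. The operator $\cE$ is elliptic and affine in $\nabla^2\varphi$, with coefficients depending smoothly on $(\varphi,\nabla\varphi,t)$. We claim that, pointwise almost everywhere,
\begin{equation}\label{eq:nl1}
|\cE(\varphi,t)-\cE(0,t)-L\varphi|\leq C(\sigma+o(1))\big(|\varphi|+|\nabla\varphi|+|\nabla^2\varphi|\big).
\end{equation}
For $x_3\geq-h-2$ we have $|\varphi|+|\nabla\varphi|+\|t\|\leq\sigma$. There \eqref{eq:nl1} follows from Taylor's formula, \eqref{eq:variation} and Proposition \ref{prop:approx}(b). For $x_3\leq-h-2$, drop the index $k$, put $\tilde u^0=u^0\circ S_t^{-1}$, and write
\[
Q_{\tau(D\tilde u)}\tilde u-Q_{\tau(D\tilde u^0)}\tilde u^0
=Q_{\tau(D\tilde u)}(\tilde u-\tilde u^0)+\big(Q_{\tau(D\tilde u)}-Q_{\tau(D\tilde u^0)}\big)\tilde u^0.
\]
The last term is at most $C\sigma|D(\tilde u-\tilde u^0)|$. However large $D\tilde u$ may be, the coefficients of $Q_{\tau(D\tilde u)}$, pulled back by $S_t$, are within $C\sigma$ of those of $\Delta+\partial_3$. The same is true of $\nu_1^{-1}L\nu_1$, by Proposition \ref{prop:approx}(d). Since $u-u^0=\varphi/\nu_1$, the claim follows.

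Next consider $\cE(0,t)$, for which the truncation is inactive. Outside the slabs $\{|x_2-ia|\leq1\}$ it equals $E$. In the $i$th slab it is a smooth function of $(t_{i2},t_{i3},x_2,\nu,A)$. This function vanishes when $\nu=\pm\ee_1$ and $A=0$, because $S_t$ preserves the planes $\{x_1=\mathrm{const}\}$. So its second derivatives in $t$ are at most $C(|\nu_2|+|\nu_3|+|A|)$. By \eqref{eq:variation}, its derivative in $t_{i\alpha}$ at $t=0$ is
\[
L(\chi_i\nu_\alpha)+\chi_i\langle\ee_\alpha,\nabla E\rangle=[L,\chi_i]\nu_\alpha=e^{-x_3/2}w_{i\alpha}.
\]
Here we used that $L\nu_\alpha+\langle\ee_\alpha,\nabla E\rangle=0$, by translation invariance.

Define $\cR$ by
\[
e^{x_3/2}\cE(\varphi,t)=\cL\psi+\sum t_{i\alpha}w_{i\alpha}+\cR(\psi,t).
\]
The preceding estimates and Proposition \ref{prop:approx}(b),(c) give, on $K$,
\[
\|\cR(\psi,t)\|_0\leq o(1)+C\rho^2+C(\sigma+o(1))\rho\leq\rho/C_0
\]
for suitable $\sigma$, $\rho$ and $a$.

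\smallskip
\emph{Step 2: a fixed point.} The set $K$ is convex. It is compact for the topology of $C^1_{\mathrm{loc}}$ convergence of $\psi$ and componentwise convergence of $t$. Assign to $(\psi,t)\in K$ the set of all solutions in $K$ of \eqref{eq:linear} with $F=-\cR(\psi,t)$. This set is convex, and it is nonempty by Proposition \ref{prop:linear}. The assignment has closed graph, since along a convergent sequence in $K$ the second derivatives converge weakly in $L^4_{\mathrm{loc}}$, and $\cR$ is affine in them.

A set-valued self-map of a compact convex set in a locally convex space, with closed graph and nonempty convex values, has a fixed point \cite{Glicksberg}. We thus obtain $(\psi,t)\in K$ with $\cE(\varphi,t)=0$. By elliptic regularity, $\varphi$ is smooth.

\smallskip
\emph{Step 3: the truncation is inactive.} On $\{x_3\leq-h-2\}$, each $u_k$ satisfies the hypotheses of Lemma \ref{lem:bottom}(i). Hence $p_{k-1}-1\leq u_k\leq p_{k+1}+1$. If $x_3\leq-h-2-2r$, the disc of radius $r$ about $S_t(x_2,x_3)$ lies in the image of this half-plane. So Lemma \ref{lem:bottom}(ii) gives $|D\tilde u_k|\leq\sigma$ at its center. Together with \eqref{eq:overlap}, this shows that $\tau(D\tilde u_k)=D\tilde u_k$ everywhere. Thus $\Phi$ satisfies \eqref{TSE}. Interior estimates give $|D^2\tilde u_k|\leq C\sigma$ on the image of the half-plane, and a uniform curvature bound on all of $\Sigma$.

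\smallskip
\emph{Step 4: embeddedness.} By the bounds of Step 3, the difference $u_{k+1}-u_k$ also satisfies the hypotheses of Lemma \ref{lem:bottom}(i). It is at least $1$ on $\{x_3=-h-2\}$, and therefore on the whole half-plane. So $q\mapsto q+\varphi Y$ is injective on $\{x_3\leq-h-2\}$. It is injective on $\{x_3\geq-h-3\}$ as well, being there a $C^1$-small perturbation of a surface with a uniform tubular neighborhood. It preserves $x_3$ on $\{x_3\leq-h-1\}$ and moves the other points by less than $1$. Hence it is injective on $\Sigma$. As $\varphi$ is bounded, it is proper, and so $\Phi$ is a proper embedding.
\end{proof}

\section{Genus, ends and wings}\label{sec:topology}

Since $M$ is diffeomorphic to $\Sigma$, its topology can be computed from the walk. Consider a finite subwalk with $\ell\geq1$ steps. After relabeling, its values are $0,\dots,m$. Let $\Sigma'$ be the union of its $\ell$ blocks and of the flat strips in the planes $x_1=p_0,\dots,p_{m+1}$ over the same range of $x_2$, cut off at $|x_3|\leq\Lambda$ for a large $\Lambda$. At an endpoint of $I$ we may prolong $\Sigma'$ along the wings, which does not change its topology. These compact surfaces exhaust $\Sigma$.

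\begin{lem}\label{lem:count}
The surface $\Sigma'$ is connected.
\begin{enumerate}[\upshape(i)]
\item If the subwalk starts at $0$ and ends at $m$, then $\Sigma'$ has connected boundary and genus $(\ell-m)/2$.
\item If it starts and ends at $0$, or starts and ends at $m$, then $\Sigma'$ has $m+1$ boundary components and genus $\ell/2-m$. Exactly $m$ of these components are horizontal graphs over the boundary of a rectangle.
\end{enumerate}
\end{lem}

\begin{proof}
Consecutive blocks share a fold. Each of the $m+2$ planes is used by some block, so every maximal run of flat strips is attached to a block. Hence $\Sigma'$ is connected. Each step contributes $m$ discs, namely a block and $m-1$ flat strips. Consecutive steps are joined along $m+1$ arcs. The Euler characteristic is therefore
\begin{equation}\label{eq:euler}
\ell m-(\ell-1)(m+1)=m+1-\ell.
\end{equation}

The boundary consists of top arcs, one near each $p_j$ for $0\leq j\leq m+1$, of bottom arcs, one in each sheet $u_k^0$ for $1\leq k\leq m$, and of side arcs. Consider a side on which the walk has the value $j$. There the fold joins the top arcs $j$ and $j+1$. By Proposition \ref{prop:approx}(d), the bottom arc $k$ is joined to the top arc $k+1$ if $j<k$, and to the top arc $k-1$ if $j\geq k$.

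In case (i), the bottom arc $k$ thus links the top arcs $k+1$ and $k-1$. The even top arcs form one chain and the odd ones form another. The two folds link $0$ with $1$ and $m$ with $m+1$, and so they close up the two chains into a single cycle.

In case (ii), we may assume by symmetry that $j=0$ on both sides. The bottom arc $k$ is joined at both ends to the top arc $k+1$, which gives $m$ graphical cycles. The two folds and the top arcs $0$ and $1$ form one more cycle.

As $\Sigma$ is properly embedded, it is orientable. In both cases the genus follows from \eqref{eq:euler}.
\end{proof}

\begin{proof}[Proof of Theorem (IV)]
Let $M$ be given by Theorem \ref{thm:main}. It is connected by Lemma \ref{lem:count}. Assertion (1) follows from Lemma \ref{lem:decay}(i) and the decay of $\varphi$ as $x_3\to+\infty$. The map $S_t$ sends $\{x_2=(i+\frac12)a\}$ to a plane $\{x_2=y_i\}$. The analogues of (2) and (3) hold for $\Sigma$ by construction, and they are preserved by the perturbation \eqref{eq:Phi}.
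\end{proof}

\begin{proof}[Proof of Theorems (I) and (II)]
Let the walk be finite, with values $0,\dots,m$. Then $M$ is complete and lies in the slab $\{p_0-1\leq x_1\leq p_{m+1}+1\}$. It has bounded curvature and uniformly bounded area in unit balls. So it has quadratic area growth, and hence finite entropy. For large $y$, each of the sets $M\cap\{\pm x_2>y\}$ consists of $m$ horizontal graphs over a half-plane and of one component on which $x_3$ is bounded below. Thus $\omega_P^\pm=m$ and $\omega_G^\pm=1$, and \eqref{eq:wings} gives $\lambda(M)=m+2$.

Write $(2,1)^g$ for $g$ repetitions of the pair $2,1$. The walk
\[
0,\,1,\,(2,1)^g,\,2,\,3
\]
is admissible, with $m=3$ and $\ell=2g+3$. By Lemma \ref{lem:count}(i), $M$ has genus $g$ and one end. This proves Theorem (I). The same $a$, and hence the same five planes, can be used for all $g$.

For Theorem (II), put $m=k-1$. Take the walk $0,1,0$ if $k=2$, and
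\[
0,\,1,\,(2,1)^g,\,2,\,\dots,\,m,\,m-1,\,\dots,\,0
\]
if $k\geq3$. Then $\ell=2m+2g$, and by Lemma \ref{lem:count}(ii) the surface has genus $g$ and $k$ ends. The $m$ graphical boundary cycles bound ends of $\Sigma$ which are horizontal graphs of small gradient over the exterior of a rectangle. The displacement $\varphi Y$ is bounded, and everywhere it is either $C^1$-small or parallel to $\ee_1$. So the corresponding ends of $M$ are planar.
\end{proof}

\begin{proof}[Proof of Theorem (III)]
For the half-infinite walk $0,1,(2,1)^g,2,3,4,\dots$, Lemma \ref{lem:count}(i) shows that $M$ is exhausted by compact surfaces of genus $g$ with connected boundary. So it has genus $g$ and one end. For the walk $j_i=|i|$, $i\in\Z$, Lemma \ref{lem:count}(ii) shows that $M$ has genus zero. As in the previous proof, each plane $x_1=p_j$ gives a planar end.

In both cases $J=\{0,1,2,\dots\}$ and $M\subset\{x_1\geq p_0-1\}$. By Theorem (IV)(1), the closure of the projection of $M$ contains all the lines $\{x_1=p_j\}$, and $p_j\to+\infty$. Its closed convex hull is therefore a half-plane.
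\end{proof}

\begin{rem}
In the same way, the walk $\dots,-1,0,1,(2,1)^g,2,3,\dots$ gives a translating helicoid with $g$ handles. Like the surfaces of Theorem (III), it has infinitely many sheets, and hence infinite entropy.
\end{rem}

\begin{rem}
The construction gives no examples of positive genus with exactly two ends. Nor do we claim that the entropy in Theorem (I) is optimal. By \cite{GMM3}, a complete embedded collapsed translator with one end and finite positive genus has entropy at least $3$, and the values $3$ and $4$ are not decided here.
\end{rem}

\end{document}
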